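\documentclass[a4paper,11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\negl}{\mathrm{negl}}
\newcommand{\tO}{\widetilde{O}}
\newcommand{\td}{\tilde{\delta}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\title{The Fourth Root of the Flip Number:\\
Tight Robustification of Symmetric Norms and Frequency Sums}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the memory cost of making a streaming algorithm robust to an adaptive
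adversary. The framework of Ben-Eliezer, Jayaram, Woodruff and Yogev turns a
static algorithm with $L$ bits into a robust one with about $L\lambda$ bits,
where $\lambda$ is the flip number of the stream. Differential privacy improves
this to $L\sqrt{\lambda}$. We show that for every symmetric norm and every
monotone frequency sum, a robust $(1\pm\eps)$-approximation on turnstile streams
needs only
\[
L\cdot\min\{\lambda^{1/4},\sqrt{L}\}\cdot\poly(\log n,1/\eps)
\]
bits. In particular, $L^{3/2}\poly(\log n,1/\eps)$ bits suffice with no
assumption on the flip number. We also prove that this trade-off is optimal for
both families, up to the $\poly(\log n,1/\eps)$ factor, for all large $L$ and
all $\lambda$ above $C\log L$. The lower bound holds against arbitrary
algorithms. It separates static from robust space polynomially, both for an
explicit norm and for a weighted version of the distinct elements problem.
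\end{abstract}

\section{Introduction}

A streaming algorithm reads a long sequence of updates once and keeps a small
summary of it. For most estimation tasks the summary has to be randomized. The
classical analysis is \emph{static}: it assumes that the updates were fixed
before the coins were tossed. This assumption fails when whoever produces the
updates can see the estimates. We determine how much extra memory is needed to
do without it, for two standard families of statistics.

\paragraph{The adversarial setting.}
A vector $x\in\Z^n$, initially zero, receives $m$ updates. Each adds an integer,
possibly negative, to one coordinate. This is the \emph{turnstile} model. We
assume that $\|x\|_\infty\le M$ throughout and that $m,M\le\poly(n)$. After each
update the algorithm outputs an estimate of $G(x)$, for a fixed function $G$. An
adversary of unbounded computational power sees the estimate and then picks the
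next update. The algorithm is \emph{robust} if, against every adversary, with
good probability all its estimates lie in $(1\pm\eps)G(x)$.

\paragraph{Generic robustification.}
Ben-Eliezer, Jayaram, Woodruff and Yogev \cite{BJWY} introduced the \emph{flip
number} $\lambda$, which counts how often $G(x)$ changes by a factor of about
$1+\eps$. They showed how to make a static algorithm with $L$ bits robust using
$\tO(L\lambda)$ bits. Here and below $\tO$ hides $\poly(\log n,1/\eps)$ factors.
Hassidim et al.\ \cite{HKMMS} reduced this to $\tO(L\sqrt\lambda)$, and Kaplan
et al.\ \cite{KMNS} constructed a problem for which the square root is needed.
Without deletions, the usual statistics have $\lambda=\tO(1)$, so their robust
and static complexities nearly agree. With deletions, $\lambda$ can be as large
as $m$. Gribelyuk et al.\ \cite{G1,G2} recently removed the dependence on
$\lambda$ for the moments $F_p$ with $p\le2$ and for some related functions.
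This leads to the following question.
\begin{quote}
\centering\emph{Is robustness nearly free for all norms and sums of the
frequencies?\\ If not, what is the right dependence on the flip number?}
\end{quote}

\subsection{Our Results}

We call $G$ \emph{admissible} if it is of one of two kinds.
\begin{itemize}
\item A \emph{symmetric norm}: a norm on $\R^n$ that is invariant under
permutations and sign changes. Examples are the $\ell_p$, top-$k$ and Orlicz
norms.
\item A \emph{monotone frequency sum}: $G(x)=\sum_i g(|x_i|)$, where $g$ is
nondecreasing, $g(0)=0$, and the positive values among $g(1),\dots,g(M)$ are
within a $\poly(n)$ factor of each other. Examples are distinct elements, all
moments $F_p$, and $\sum_i|x_i|\log|x_i|$. No smoothness or convexity is assumed.
\end{itemize}

\begin{theorem}[Robustification; see Theorems \ref{thm:free} and \ref{thm:flip}]
\label{thm:main}
There is a constant $c>0$ for which the following holds. Let $G$ be admissible.
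Suppose that a static turnstile algorithm with $L$ bits gives a
$(1\pm c\eps)$-approximation of $G$ at the end of the stream, with probability
$2/3$. Then $G$ has a robust $(1\pm\eps)$-approximation algorithm, for turnstile
streams of flip number at most $\lambda$, that fails with probability
$n^{-\omega(1)}$ and uses
\[
\tO\big(L\cdot\min\{\lambda^{1/4},\sqrt L\}\big)
\]
bits. In particular, $\tO(L^{3/2})$ bits suffice for all turnstile streams.
\end{theorem}

The algorithm needs no random oracle and no cryptographic assumption. One might
hope to improve the bound to $\tO(L)$, as in the insertion-only model. Our second
result rules this out, and shows that both exponents are optimal.

\begin{theorem}[Matching attack; see Theorem \ref{thm:attack}]\label{thm:lower}
There is a constant $C$ for which the following holds. For all integers
$L\ge C$ and $\lambda\ge C\log L$ there are $n=\poly(L)$, a monotone frequency
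sum and a symmetric norm, each with a static algorithm of $\tO(L)$ bits, for
which every robust $(1\pm\frac1{100})$-approximation on streams of flip number at
most $\lambda$ needs $\Omega(L\cdot\min\{\lambda^{1/4},\sqrt L\})$ bits.
\end{theorem}

The hard sum counts distinct elements, with weight $L+2$ on each element that is
repeated. The hard norm is $\ell_1$ plus a multiple of a top-$k$ norm. We know of
no earlier polynomial separation between static and robust space for a function
in either family. Table \ref{tab} compares the bounds.

\begin{table}[ht]
\centering\small
\begin{tabular}{|l|l|l|l|}
\hline
\textbf{Functions} & \textbf{Approx.} & \textbf{Robust space} & \textbf{Reference}\\
\hline\hline
Any & $1\pm\eps$ & $\tO(L\lambda)$ & \cite{BJWY}\\
Any & $1\pm\eps$ & $\tO(L\sqrt\lambda)$ & \cite{HKMMS}\\
Approximate triangle inequality & $2^{O(C)}$ & $\tO(Ln^{1/C})$ & \cite{G1}\\
$F_p$, $0\le p\le2$ & $1\pm\eps$ & $\tO(1)$ & \cite{G1,G2}\\
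\hline
Every admissible function & $1\pm\eps$ &
 $\tO(L\min\{\lambda^{1/4},\sqrt L\})$ & Theorem \ref{thm:main}\\
Some admissible functions & $1\pm0.01$ &
 $\Omega(L\min\{\lambda^{1/4},\sqrt L\})$ & Theorem \ref{thm:lower}\\
\hline
\end{tabular}
\caption{Robust space on turnstile streams when the static space is $\tO(L)$.}
\label{tab}
\end{table}

The optimality is over each family, and a particular function may have a smaller
overhead. We do not optimize the polynomial in $\log n$ and $1/\eps$, so nothing
is gained when $\lambda=\tO(1)$.

\paragraph{Where the fourth root comes from.}
Both families reduce to counting coordinates of a given size, which may form only
a $1/L$ fraction of the effective support. A static algorithm does this with
$\tO(L)$ samples. If a sample influences $J$ published answers, differential
privacy protects it at a cost of $\sqrt J$. So coordinates that influence fewer
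than $\sqrt\lambda$ answers cost a factor $\lambda^{1/4}$. A coordinate that
influences more answers has appeared often enough to be found by fresh samples,
which know nothing about the past. Our main tool, the \emph{sample relay}, keeps
handing such coordinates over to fresh samples. The attack shows that
$\sqrt\lambda$ is the right threshold: in small space, an item that appears
$\sqrt\lambda$ times in $\lambda$ rounds cannot be told from noise.

\subsection{Other Previous Work}

Difference estimators \cite{WZ,ACSS} improve the dependence on $\eps$ in robust
algorithms, and dense--sparse trade-offs \cite{BEO} improve the dependence on
$m$. Fixed linear sketches are not robust \cite{HW}.

The closest algorithms to ours are those of \cite{G1,G2,G3}. In the
estimator--corrector--learner framework of \cite{G1}, an old sketch checks the
predictions of a younger one, which learns from its mistakes, much as in private
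multiplicative weights \cite{HR}. For sketchable norms, \cite{G2} obtains a
robust approximation whose factor grows with the size of the sketch. The paper
\cite{G3} obtains the optimal power of $\eps$ for $F_2$. It uses a hierarchy in
which neighboring levels are compared privately and progress is measured by one
shared potential. Our relay has this architecture too. What is new is a learner
for rare events that can be represented by independent, replaceable samples of
$\tO(1)$ bits each. It borrows from sample-and-hold \cite{EV} and Winnow
\cite{Lit}.

Charging a sample only for the answers that it influences comes from
\cite{KMS,CL}, and was applied to robust sketches in \cite{CLNSSS,CSS}.
Lemma \ref{lem:gen} is a version of this idea, combined with the moment argument
for generalization of \cite{DFHPRR}. The reduction to counting follows the
level-set method \cite{IW} and the static theory of symmetric norms \cite{BBCKY}
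and frequency sums \cite{BO,BCWY}. The attack combines interactive
fingerprinting \cite{HU,SU}, which also underlies \cite{KMNS}, with a direct sum
for the needle problem \cite{LZ,BGLWWZ}. Its Hellinger step is a form of an
inequality of Jayram \cite{Jay}.

\subsection{Open Questions}

We do not know the right trade-off for non-monotone $g$, or the best powers of
$1/\eps$ and $\log n$. It would also be interesting to characterize the
admissible functions whose overhead is $\tO(1)$.

\section{Preliminaries}

We assume that $n$ is large, $1/n\le\eps\le1/2$ and $1\le L\le n$. The static
algorithm of Theorem \ref{thm:main} is used only in the analysis, on streams of
length at most $3n$ with entries at most $n+4M$. We do not count the space needed
to evaluate $G$ on a vector given by its histogram. Real numbers are stored with
$\tO(1)$ bits, enough to make rounding errors negligible.

Put $\Lambda=\lceil\ln^2n\rceil$. We write $\negl$ for $n^{-\omega(1)}$, and
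``w.h.p.'' means with probability $1-\negl$. Our working accuracy is
$\delta=(\eps/\log n)^C$ for a large constant $C$. The symbol $\td$ denotes any
quantity at most $\delta\log^{O(1)}n$, with exponent independent of $C$. We
write $x_S$ for $x$ with the coordinates outside $S$ set to zero. The
\emph{effective support at scale $w$} is
\[
\psi_w(x)=\sum_i\min\{1,x_i^2/w^2\}.
\]
It satisfies $\psi_w(x-x')\le2\psi_w(x)+2\psi_w(x')$, and
$\psi_{w'}\le(w/w')^2\psi_w$ for $w'\le w$.

Let $G_t$ be the value of $G$ after $t$ updates. The \emph{flip number} of a
stream is the largest $k$ for which there are times $t_1<\dots<t_k$ with
$G_{t_{j-1}}\notin(1\pm\eps/8)G_{t_j}$ for $1<j\le k$.

\begin{fact}[{\cite[Lemma 3.2]{BJWY}}]\label{fact:flip}
Let $\widehat G_t=(1\pm\eps/8)G_t$ for all $t$. Start with the output
$\widehat G_0$, and reset it to $\widehat G_t$ whenever it lies outside
$(1\pm\eps/2)\widehat G_t$. Then the output is always in $(1\pm\eps)G_t$, and the
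number of resets is smaller than the flip number.
\end{fact}

For a power of two $N$, a \emph{sample of rate $1/N$} is a set $S\subseteq[n]$
that contains each element with probability $1/N$, $\Lambda$-wise independently.
It takes $\tO(1)$ bits to store.

\begin{fact}\label{fact:cs}
Let $S$ have rate $1/N$.
\emph{(a)} If $c\in[0,1]^n$ and $\sum_ic_i=\tO(N)$, then
$\sum_{i\in S}c_i=\tO(1)$ w.h.p.
\emph{(b)} If $\psi_w(z)=\tO(N)$, then a CountSketch of $z_S$ with $\tO(1)$ bits
w.h.p.\ gives every $z_i$, $i\in S$, up to $\pm\delta^3w$.
\end{fact}

Part (a) is the usual moment bound. By (a), in part (b) the vector $z_S$ has
$\tO(1)$ entries above $w$, and the rest has squared norm $\tO(w^2)$. So (b)
follows from the tail guarantee of CountSketch \cite{CCF}.

\begin{fact}[\cite{CKS}]\label{fact:disj}
Suppose $t\ge2$ players hold subsets of $[q]$ that are either pairwise disjoint,
or have one element common to all and are otherwise disjoint. A one-way protocol
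that decides which, with probability $2/3$, has a message of $\Omega(q/t^2)$ bits.
\end{fact}

\subsection{Roadmap}
Section \ref{sec:tools} develops the sample relay. Section \ref{sec:bumps} uses
it to count coordinates near a given value. Section \ref{sec:main} proves Theorem
\ref{thm:main}. Section \ref{sec:attack}, which can be read on its own, proves
Theorem \ref{thm:lower}.

\section{Tools for Robustness}\label{sec:tools}

\subsection{Charged Measurements}

Our algorithms make public announcements. The \emph{transcript} consists of these
and the stream updates. The adversary may see all of it, and the outputs are
functions of it. The private memory consists of \emph{particles}. Each particle
has an independent random seed, and its state is a function of its seed and the
transcript.

Particles are partitioned into \emph{pools}. A pool has a \emph{budget} $J\ge1$
and a \emph{floor} $D$. A \emph{statistic} of a pool is a sum $Y=\sum_kX_k$ over
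its particles, where $X_k\in[0,1]$ depends on the seed of $k$ and the transcript
so far. Its \emph{population value} $\bar Y$ is the expectation of this sum when
the transcript is held fixed and all seeds are drawn afresh.

Put $r=\lceil\Lambda/\delta\rceil$ and $\kappa=r\Lambda$. A \emph{measurement}
takes statistics from one or more distinct pools. For each of them it draws
\[
\widetilde Y=(Y+D)e^{Z},
\]
with independent Laplace noise $Z$ of scale $\delta/\kappa$. Depending on these
values and the transcript, it either \emph{publishes} them, or discards them and
announces $\bot$. A published statistic has \emph{price}
$\pi=\min\{1,D/\widetilde Y\}$, and particle $k$ is \emph{charged} $\pi X_k$.
Measurements are the only way in which seeds affect the transcript.

\begin{lemma}[Charged measurements]\label{lem:gen}
There is $P=\tO(1)$ with the following property. Suppose that there are
$\poly(n)$ particles and statistics, and that $D\ge P\sqrt J$ in every pool.
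Suppose that, for every seed and transcript, the total charge of a particle is at
most its budget. Then w.h.p.\ every statistic, measured or not, satisfies
$Y+D=e^{\pm O(\delta)}(\bar Y+D)$, and every noisy value satisfies
$\widetilde Y=e^{\pm O(\delta)}(\bar Y+D)$.
\end{lemma}

\begin{proof}
We may assume that the adversary is deterministic. Let $P=C_1r\kappa^2/\delta$
for a large constant $C_1$.

\emph{Stability.} Fix two seed vectors that differ on a set $I$ of $r$ particles.
Let $\mathsf P,\mathsf Q$ be the two laws of the transcript, and use primes for
the second seed vector. For a measurement after a common history, let
\[
d_k=\frac{2\kappa}{\delta}\cdot\frac{X_k+X'_k}{Y+D},\qquad d=\sum_{k\in I}d_k .
\]
Here $Y,D$ belong to the pool of $k$, and $d_k=0$ if that pool is not measured.
Since $D\ge2r$, the likelihood ratio $1+\rho=d\mathsf Q/d\mathsf P$ of the
announcement lies in $e^{\pm d}$. Also $d_k\le4\kappa/(\delta D)$, so
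$\kappa d\le4/C_1$.

Let $p$ be the $\mathsf P$-probability of publishing. We have $\E\rho=0$,
$|\rho|\le2d$ and $\mathsf P(\bot)|\rho(\bot)|\le2dp$. Hence $\E\rho^2\le8d^2p$
and $\E(1+\rho)^{-\kappa}\le1+O(\kappa^2d^2p)$. Thus, for an absolute constant
$C_0$,
\[
(d\mathsf P/d\mathsf Q)^{\kappa}\exp\Big(-C_0\kappa^2\sum_{\text{published}}d^2\Big)
\]
is a $\mathsf P$-supermartingale along the transcript. Except with probability
$\poly(n)e^{-\kappa}$, all noises have $|Z|\le\delta$. In that case
$D/(Y+D)\le2\pi$ at each publication, so the budget gives
$\sum_{\text{published}}d_k\le8\kappa J/(\delta D)$. By Cauchy--Schwarz,
$\sum_{\text{published}}d^2\le32/(C_1\kappa)^2$. Markov's inequality now shows
that every $[0,1]$-valued function $F$ of the transcript satisfies
\begin{equation}\label{eq:stab}
\E_{\mathsf P}F\le2\,\E_{\mathsf Q}F+\poly(n)2^{-\kappa}.
\end{equation}

\emph{Generalization.} Consider one statistic. Now let $X'_k$ and $Y'$ be its
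values for independent fresh seeds, on the actual transcript. For a tuple $I$ of
$r$ distinct particles, exchange the actual and fresh seeds on $I$. On a fixed
transcript this moves $Y'$ by at most $r$, so \eqref{eq:stab} gives
\[
\E\frac{\prod_{k\in I}X_k}{(Y'+2r)^r}\le
2\,\E\frac{\prod_{k\in I}X'_k}{(Y'+r)^r}+\poly(n)2^{-\kappa}.
\]
Summing over the $\poly(n)^r$ tuples yields $\E[((Y-r)_+/(Y'+2r))^r]\le3$. Hence
$Y\le e^\delta Y'+O(r)$ w.h.p. The same argument applies with the roles of $Y$
and $Y'$ reversed. Given the transcript, $Y'$ is a sum of independent terms, so
$Y'=e^{\pm\delta}\bar Y\pm O(r)$ w.h.p. Since $r\le\delta D$, a union bound
completes the proof.
\end{proof}

Call a transcript \emph{good} if each of its announcements can result from noisy
values that satisfy the conclusion of Lemma \ref{lem:gen}. Until the end of
Section \ref{sec:main} we fix a good transcript and argue by induction on its
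prefixes. Probabilities will refer to a fresh seed run on this fixed transcript,
so static guarantees such as Fact \ref{fact:cs} apply. The algorithms stop after
a polynomial number of steps, and we will see that a good transcript does not
reach this limit. On a good transcript each publication satisfies
\begin{equation}\label{eq:price}
\pi\bar Y\le2D .
\end{equation}

\subsection{Labels}

We use a locality-sensitive hash in the style of \cite{DIIM}. Its parameters are
a rate $1/N$, a power of two $\Delta$ (possibly below $1$), and a number of rows.
The seed $\omega$ consists of a sample $S_\omega$ of rate $1/N$ and,
independently for each row, a $4$-wise independent sign vector $\xi$ and a
uniform $u\in\{0,\dots,\lceil\Delta\rceil-1\}$. The \emph{label} $y_\omega(x)$
lists, for each row, the number
$\lfloor(\ip{\xi}{x_{S_\omega}}+u)/\Delta\rfloor$.

One row separates two integer vectors with difference $z$ with probability
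\begin{equation}\label{eq:sep}
\E\min\{1,|\ip{\xi}{z_{S_\omega}}|/\Delta\}\le
\psi_\Delta(z)/N+\sqrt{\psi_\Delta(z)/N}.
\end{equation}
The inequality uses a union bound for the entries above $\Delta$ and the second
moment for the others. If $z_i=0$, it also holds conditioned on $i\in S_\omega$.

A particle created in mid-stream, when the vector is $x$, can test at any later
time whether the current vector has label $y_\omega(x)$. Besides the later
updates it needs only the residues
$(\ip{\xi}{x_{S_\omega}}+u)\bmod\lceil\Delta\rceil$. These are uniform and
independent of $S_\omega$ and the signs, so the particle draws them as part of
its seed.

Let $\mathcal X$ be the set of pairs $(\omega,y)$, where $(\omega,y)$ has measure
$\Pr[\omega]$. Integrals, inner products and $\|\cdot\|_1$ of functions on
$\mathcal X$ refer to this measure. If the $t$-th query is made when the vector
is $x$, let $q_t$ be the indicator of $\{(\omega,y_\omega(x))\}_\omega$. Thus
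$\|q_t\|_1=1$. Queries are made at moments determined by the transcript.

\subsection{The Sample Relay Technique}

\begin{definition}\label{def:source}
A \emph{source} is a particle of $\tO(1)$ bits that reports a number
$X_t\in[0,1]$ at query $t$. It has \emph{mass at most $\mu$} if, for some
$B=\tO(1)$ and on every prefix of a good transcript, there are nonnegative
functions $v_t$ on $\mathcal X$, depending on the seed and with $v_0=0$, such that:
\begin{enumerate}
\item $X_t=e^{\pm O(\delta)}\ip{v_t}{q_t}\pm\negl$ w.h.p.;
\item $\E v_t\le B$ pointwise;
\item $V=\sum_t\|(v_t-v_{t-1})_+\|_1$ is always at most $B$, and $\E V\le\mu$.
\end{enumerate}
\end{definition}

The functions $v_t$ appear only in the analysis. All copies of a source are
created at the outset, and they cannot be replaced later.

\begin{lemma}[Sample relay]\label{lem:relay}
Let $1/\poly(n)\le\alpha\le\mu=\tO(1)$. Given a source of mass at most $\mu$, one
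can answer $\poly(n)$ queries with estimates $\E X_t\pm\td(\E X_t+\alpha)$, using
$\tO(\alpha^{-1}\sqrt{\mu/\alpha})$ bits.
\end{lemma}

We build a chain of levels, each of which learns to imitate the one before it.
Level $0$ is the source, and the last level proposes the answers. A particle in
the chain is deleted when its budget runs out, and its level then relearns what
was lost. We show that relearning uses the previous level much less than this
level was used.

Take $\alpha$ and $\mu$ to be powers of two. All pools will have budget
$\tO(\mu/\alpha)$, so we give them a common floor $D=\tO(\sqrt{\mu/\alpha})$, a
large enough power of two. Let $s=D/\alpha$. Level $0$ is a pool of $s$ copies of
the source. For now we ignore its budget and put $h_0=\E v_t$. The analysis of
the chain uses only the following properties of $h_0$:
\begin{equation}\label{eq:top}
0\le h_0\le B,\qquad \|h_0\|_1\le\mu,\qquad
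\text{the decreases of $h_0$ over time have total integral at most }\mu .
\end{equation}

\paragraph{The levels.}
With $c$ a small constant, set
\[
\eta=\frac\alpha\mu,\quad d_0=\Big\lceil\frac\Lambda\delta\Big\rceil,\quad
\theta^*=d_0+\Big\lceil\frac B\eta\Big\rceil,\quad
K=\Big\lceil\frac{20}{\delta\eta}\Big\rceil,\quad
\gamma=\frac{c\delta}{d_0},\quad J_1=\frac{64\theta^*}{\gamma\delta}.
\]
Let $H=O(\log n)$ be the least integer for which $\gamma^{1-H}$ is at least the
number of queries.

Conceptually, each level $j\in[H]$ has a stack of \emph{tokens} at every point of
$\mathcal X$. The stacks start empty, and $\theta_j$ denotes their height.
Popping an empty stack does nothing. Pushing on a stack of height $\theta^*$ also
discards its bottom token. The top token has depth $0$, and a token at depth $d$
has weight $\varpi(d)=\min\{1,e^{\delta(d-d_0)}\}$. Let
\[
\ell(\theta)=\eta\sum_{d<\theta}\varpi(d),\qquad h_j=\ell(\theta_j).
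\]
The definitions give
\begin{equation}\label{eq:link}
\ell(\theta+1)\le\min\{e^\delta\ell(\theta)+\negl,\ \ell(\theta)+\eta\},\qquad
\theta\le d_0+\ell(\theta)/\eta,\qquad B\le\ell(\theta^*)\le\eta\theta^* .
\end{equation}

The stacks are represented by sampling. A push always acts on all stacks in the
support of the current $q=q_t$. It creates $\eta s$ particles in the pool of the
level. Each has its own fresh $\omega$ and follows the token just placed at
$(\omega,y_\omega(x))$. It stores the depth and the charge of that token, and it
is erased when the token disappears.

For $0\le j\le H$ put
\[
f_j=\ip{h_j}{q}+\alpha,\qquad m_j=\|h_j\|_1+\alpha .
\]
Let $j\ge1$. The sum of the weights of the particles has population value
$s\|h_j\|_1$. The same sum over the particles whose label matches the current
vector has population value $s\ip{h_j}{q}$. Dividing the noisy values by $s$, we
can therefore \emph{measure} $m_j$ and $f_j$. We measure $f_0$ by summing the
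reports of the sources. After enlarging $\delta$ by a constant factor, each
measured value is within $e^{\pm\delta}$ of the true one.

\paragraph{The algorithm.}
On each query, repeat the following \emph{pass} until it reaches Step 4.
\begin{enumerate}
\item For $j=1,\dots,H$, measure $m_j$. If the value exceeds $2\mu e^{4\delta j}$,
publish it, pop all stacks of level $j$, and end the pass.
\item Measure $f_H$ and publish the value $a$.
\item For $j=H,\dots,1$, measure $f_{j-1}$. If the value is above (respectively,
below) the interval $ae^{\pm4\delta(H-j+1)}$, publish it, push on (respectively,
pop) the stacks of level $j$ in the support of $q$, and end the pass.
\item Answer $a-\alpha$.
\end{enumerate}
An update in Step 1 or 3 is a \emph{correction} of level $j$. There are two more
rules. After every $K$-th push on a level, we pop all its stacks; this is a
\emph{scheduled} pop. At the end of each pass, we delete every token whose charge
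is at least $J_1$.

Thus the levels respect the budget $J_1+1=\tO(\mu/\alpha)$. Within a stack, a
deeper token is older and has always had at least as large a weight, so its
charge is at least as large. Deletions therefore occur at the bottom of the stack
and change no other depth. This is why a particle can follow its token without
knowing any other particle.

\begin{lemma}\label{lem:chain}
Under \eqref{eq:top}, each answer satisfies $a=e^{\pm O(\delta H)}f_0$. The chain
makes $\poly(n)$ passes, publishes $\tO((\mu/\alpha)^2)$ measurements of level
$0$, and holds $\tO(s)$ particles at a time.
\end{lemma}

\begin{proof}
Accuracy follows from the last test in Step 3. We always have $m_j\le4\mu$.
Indeed, $m_0\le2\mu$; a push occurs only after Step 1 has certified $m_j\le3\mu$;
and by \eqref{eq:link} a push multiplies $m_j$ by at most $e^\delta+\negl$.

Define the potential
\[
W=\sum_{j=1}^H\gamma^{j-1}W_j,\qquad
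W_j=\int\Big(h_{j-1}\theta_j-\sum_{z=1}^{\theta_j}\ell(z)\Big).
\]
Initially $W=0$, and always $W\le8\mu\theta^*$. By \eqref{eq:top}, changes of
$h_0$ lower $W$ by at most $\mu\theta^*$ in total. We bound the other changes in
turn, with the convention $W_{H+1}=0$.

\emph{Pushes.} When level $j$ is pushed, $f_j$ has passed its test and $f_{j-1}$
has failed, so $f_{j-1}\ge e^{2\delta}f_j$. On the support of $q$, the integrand
of $W_j$ increases by at least $h_{j-1}-e^\delta h_j-\negl$. This also holds for
full stacks, where $h_j=\ell(\theta^*)\ge h_{j-1}$. So $W_j$ gains at least
$f_{j-1}-e^\delta f_j\ge\delta f_j$. Since $h_j$ grows, $W_{j+1}$ does not
decrease.

\emph{Correcting pops.} A pop increases the integrand of $W_j$ by at least
$h_j-h_{j-1}$, also when the stack is empty. It lowers $h_j$ by at most
$\min\{\eta,h_j\}$. By \eqref{eq:link}, it thus lowers the integrand of $W_{j+1}$
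by at most $d_0h_j+h_{j+1}$. In Step 3 we have $f_j\ge e^{2\delta}f_{j-1}$, and
$f_{j+1}=O(f_j)$ because both are within a constant factor of $a$. So $W_j$ gains
at least $\delta f_j$ and $W_{j+1}$ loses $O(d_0f_j)$. In Step 1 we have
$m_j\ge e^{2\delta}m_{j-1}$ and $m_{j+1}\le4\mu\le2m_j$, so the same holds with
$m_j$ in place of $f_j$.

Since $f_j,m_j\ge\alpha$, the choice of $\gamma$ ensures that every correction of
level $j$ increases $W$ by at least $\gamma^{j-1}\delta\alpha/2$.

\emph{Scheduled pops.} By the same pointwise bounds, a scheduled pop lowers $W$
by at most $\gamma^{j-1}(4\mu+O(\gamma d_0\mu))\le5\mu\gamma^{j-1}$. This is at
most $\gamma^{j-1}\delta\alpha/4$ for each of the $K$ pushes that precede it.

\emph{Deletions.} By \eqref{eq:price}, a publication on level $j\ge1$ adds at
most $2\alpha/\eta$ to the integral of the total charge in a stack. So the
integral of the number of deleted tokens is at most $2\alpha/(\eta J_1)$ per
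publication. A deletion lowers each of the integrands of $W_j$ and $W_{j+1}$ by
at most $\eta\theta^*$. The amortized loss in $W$ per publication on level $j$ is
therefore at most
\[
\gamma^{j-1}\cdot4\alpha\theta^*/J_1=\gamma^{j}\delta\alpha/16 .
\]
A pass that corrects level $j$ publishes at most twice, on levels of index at
least $j-1$. It thus loses at most $\gamma^{j-1}\delta\alpha/8$. A pass that
reaches Step 4 publishes only on level $H$. By the choice of $H$, all such passes
together lose at most $\alpha$.

Each correction of level $j$ therefore has a net gain of at least
$\gamma^{j-1}\delta\alpha/8$. There are
$O(\gamma^{1-j}\mu\theta^*/(\delta\alpha))$ of them. This is $\poly(n)$ for every
$j$. For $j=1$ it is $\tO((\mu/\alpha)^2)$, and level $0$ is published only when
level $1$ is corrected.

\emph{Space.} The population value of the number of particles on level $j$ is
$s\eta\|\theta_j\|_1$. By \eqref{eq:link} this is at most $s(4\mu+d_0\eta U)$,
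where $U$ is the measure of the nonempty stacks. Look back over the last $d_0+1$
scheduled pops, or to the start if there have been fewer. The stacks pushed
during this period have measure at most $(d_0+2)K$. Any other nonempty stack had
height above $d_0$ when the period began, and so had $h_j\ge\eta$. Such stacks
have measure at most $4\mu/\eta$. Hence $\eta U=\tO(1)$. Lemma \ref{lem:gen}
transfers the bound $\tO(s)$ to the actual number of particles.
\end{proof}

It remains to respect the budget of the source, whose copies we cannot delete.

\begin{proof}[Proof of Lemma \ref{lem:relay}]
For $k=0,\dots,\log_2(\mu/\alpha)$ run a separate chain, with $\mu_k=2^{-k}\mu$
in place of $\mu$. Each copy of the source starts in \emph{class} $0$. While it
is in class $k$ it reports only to chain $k$. It moves to class $k+1$ at the end
of the pass in which its charge from chain $k$ reaches $J_0$, where
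$J_0=\tO(\mu/\alpha)$ is chosen below. Beyond the last class it reports to no
chain. So its total charge is always $\tO(\mu/\alpha)$.

For chain $k$ take $h_0=\E[v_t\cdot\one(\text{class }k)]$. We show by induction
that
\[
\E[V\cdot\one(\text{class $k$ is reached})]\le\mu_k .
\]
This implies \eqref{eq:top} for chain $k$. Indeed, for each seed the total
increase of $v_t\one(\text{class }k)$ is at most $V$, and this bounds both its
integral and its total decrease.

The claim holds for $k=0$. If it holds for $k$, then chain $k$ publishes level
$0$ only $\tO((\mu_k/\alpha)^2)$ times. By \eqref{eq:price}, each of these
publications charges a fresh copy at most $2\alpha$ in expectation. So the copy
reaches class $k+1$ with probability $\tO(\mu_k^2/\alpha)/J_0$. For a suitable
$J_0$ this is at most $\mu_{k+1}/B$, and $V\le B$ completes the induction.

The last chain has $\mu_k=\alpha$ and publishes level $0$ only $\tO(1)$ times.
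Taking $J_0$ larger than this number, no copy leaves the last class. The answers
of the $O(\log n)$ chains thus sum to $\E X_t\pm\td(\E X_t+\alpha)$. The space is
$\tO(s)$.
\end{proof}

\section{Counting Coordinates Near a Given Value}\label{sec:bumps}

Let $w$ be a power of two between $1/\poly(n)$ and $\poly(n)$. A \emph{bump of
width $w$} is a function $\phi:\R\to(0,1]$ such that $\ln\phi$ is
$(1/w)$-Lipschitz, $\int\phi=O(\Lambda w)$, and $\phi(0)=\negl$. We want to
estimate $\Phi(x)=\sum_i\phi(x_i)$. Note that $\Phi(x)\le\psi_w(x)+\negl$. The
first step is to find the right sampling rate.

\begin{lemma}\label{lem:scale}
With $\tO(1)$ bits one can robustly report, at all times, a power of two $N\ge1$
with $\psi_w(x)\le N=O(1+\psi_w(x))$.
\end{lemma}

\begin{proof}
For each power of two $N=O(n)$, use labels with one row, rate $1/N$ and
$\Delta=w$. Consider the source with seed $\omega$ that reports whether
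$y_\omega(x)=y_\omega(0)$. It has mass $1$: take $v_t$ to be the indicator of the
point $(\omega,y_\omega(0))$, divided by $\Pr[\omega]$. Lemma \ref{lem:relay}
with $\alpha=\mu=1$ estimates $p_N=\Pr[y_\omega(x)\ne y_\omega(0)]$ up to
$\pm\td$. Report the least $N$ whose estimate is at most $1/400$.

By \eqref{eq:sep}, $N=O(1+\psi_w(x))$. Suppose that $\psi_w(x)\ge N$. By the
Paley--Zygmund inequality, $\psi_w(x_{S_\omega})\ge1/2$ with probability at least
$1/8$. Given this, the same inequality gives $|\ip{\xi}{x_{S_\omega}}|\ge w/2$
with probability at least $1/12$. So $p_N\ge1/192$, and $N$ is not reported.
\end{proof}

\subsection{Sums over Few Coordinates}

\begin{lemma}\label{lem:weighted}
Fix a bump $\phi$ of width $w$, a power of two $N$, and
$1/\poly(n)\le\alpha\le\mu=\tO(1)$. Suppose that $\psi_w(x)\le N$ at every query.
Let
\[
F_t=\sum_ic_{t,i}\,\phi(x_i-z_i),
\]
where $z$ does not depend on $t$, and both $z$ and the $c_{t,i}\ge0$ are
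determined by the transcript. Put $c_{0,i}=0$ and
$c^*_i=\sum_t(c_{t,i}-c_{t-1,i})_+$. Assume that:
\begin{enumerate}
\item[(a)] $c_i^*\le1$ for all $i$, and $\sum_ic_i^*\le\mu N$;
\item[(b)] a particle of $\tO(1)$ bits with a sample $S$ of rate $1/N$ can
w.h.p.\ compute each term $i\in S$ of $F_t$, up to a factor $e^{\pm O(\delta)}$
and a negligible additive error.
\end{enumerate}
Then one can estimate every $F_t$ up to $\pm\td(F_t+\alpha N)$ with
$\tO(\alpha^{-1}\sqrt{\mu/\alpha})$ bits.
\end{lemma}

\begin{proof}
Use labels with $\Lambda$ rows, $\Delta\in(\delta w/2,\delta w]$ and rate $1/N'$,
where $N'=\tO(N)$ is large enough. Let $e_i$ be the $i$-th unit vector, and define
\[
b_i(\omega,y)=\one(i\in S_\omega)\cdot
\sup\{\phi(a-z_i):a\in\R,\ y_\omega(ae_i)=y\},
\]
with $\sup\emptyset=0$. If $i\in S_\omega$, values of $a$ with the same label are
within $\Delta$ of each other, and an interval of length $\Delta$ meets
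$O(\Lambda)$ labels. Hence $\|b_i\|_1=\tO(1/N')$. We claim that
\begin{equation}\label{eq:lift}
N'\ip{b_i}{q_t}=e^{\pm O(\delta)}\phi(x_i-z_i)\pm\negl .
\end{equation}

Condition on $i\in S_\omega$. Since $\psi_\Delta(x)\le4N/\delta^2$, inequality
\eqref{eq:sep} shows that $x$ and $x_ie_i$ have the same label with probability
at least $1-\delta$. This gives the lower bound. For the upper bound, consider in
each row the noise $Z=\xi_i\ip{\xi}{(x-x_ie_i)_{S_\omega}}$. Given $S_\omega$, it
has mean zero and $\E Z^4\le3(\E Z^2)^2$. So each of the events $Z\ge0$ and
$Z\le0$ has probability at least $1/12$, and w.h.p.\ each occurs in some row. If
$y_\omega(x)=y_\omega(ae_i)$, then $|x_i-a+Z|<\Delta$ in every row, and these two
rows give $|x_i-a|<\Delta$. This proves \eqref{eq:lift}.

By Fact \ref{fact:cs}, there is $B_0=\tO(1)$ such that w.h.p.\
$\sum_{i\in S}c_i^*\le B_0/2$, and likewise for $S_\omega$. The source adds up its
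estimates of the terms $i\in S$, divides by $B_0$, and truncates at $1$. Thus
$\E X_t=e^{\pm O(\delta)}F_t/(B_0N)\pm\negl$. Take
\[
v_t=\frac{N'}{B_0}\sum_{i\in S}c_{t,i}\,b_i ,
\]
but set it to zero for those $S$, and at those $\omega$, that violate the bound
$B_0/2$. Condition 1 of Definition \ref{def:source} follows from \eqref{eq:lift}.
Condition 2 holds because at the remaining $\omega$ we have
$\E v_t\le\frac{N'}{B_0N}\sum_{i\in S_\omega}c_i^*=\tO(1)$. Finally
$V=\tO(\sum_{i\in S}c_i^*)$, so $V=\tO(1)$ and $\E V=\tO(\mu)$. Apply Lemma
\ref{lem:relay} with $\alpha/B_0$ in place of $\alpha$.
\end{proof}

We will select coordinates with the soft step
$\chi(z)=1/(1+e^{-\Lambda(z-1)})$. It is negligible for $z\le1/2$ and is
$1-\negl$ for $z\ge3/2$. Both $\ln\chi$ and $\ln(1-\chi)$ are
$\Lambda$-Lipschitz. So if $z\ge0$ is known up to $\pm O(\delta^2)(1+z)$, then
$\chi(z)$ and $1-\chi(z)$ are known to the accuracy required in (b).

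\subsection{Sums over All Coordinates}

We write $\Phi$ as a telescoping sum of terms that each involve $\tO(N)$
coordinates. The difficulty is that $\Phi(x-x')$ can be far larger than $\Phi(x)$
and $\Phi(x')$, so the terms could nearly cancel. We damp the coordinates that
cause this.

\begin{lemma}\label{lem:all}
With $\tO(L^{3/2})$ bits one can robustly estimate $\Phi(x)$ at all times, up to
$\pm\td(\Phi(x)+N/L)$. Here $N$ is the value reported by Lemma \ref{lem:scale}.
\end{lemma}

\begin{proof}
Put $\alpha=1/L$. We run one structure for each $N$ and consult it only at the
times when $N$ is reported. Number these times $t=1,2,\dots$, let $x^t$ be the
vector at time $t$, and let $x^0=0$. For
$0\le j\le H'=\lceil\log_2(m+1)\rceil$ let $\tau_j=2^j\lfloor t/2^j\rfloor$. A
\emph{$j$-block} is a maximal period in which $\tau_j$ is constant. Each
$j$-block has an implicit vector $A_j\ge0$, which starts at zero. Define
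\[
T_j=\sum_i\frac{\phi(x_i^t-x_i^{\tau_j})}{1+A_{j,i}} .
\]
To \emph{damp} $j$ is to add $\phi(x_i^t-x_i^{\tau_j})$ to $A_{j,i}$ for all $i$.
We will do so only when
\begin{equation}\label{eq:damp}
T_j\ge12(\Phi(x^t)+\alpha N).
\end{equation}
In particular $H'$ is never damped, so $T_{H'}=\Phi(x^t)$. Also $T_0=\negl$.

\emph{Damping affects few coordinates.} Let $I=\{i:|x_i^{\tau_j}|\ge w\}$, so
$|I|\le N$. By \eqref{eq:damp}, the terms of $T_j$ outside $I$ sum to at most
$e\Phi(x^t)\le T_j/4$. Damping increases $\ln(1+A_{j,i})$ by between one half and
all of the $i$-th term. So $\sum_{i\in I}\ln(1+A_{j,i})$ increases by at least
$3T_j/8\ge\alpha N$, which is more than the increase outside $I$. After $k$
dampings this sum is at most $N\ln(1+k)$. Hence a block is damped $\tO(L)$ times,
and
\begin{equation}\label{eq:few}
\sum_i\ln(1+A_{j,i})=\tO(N).
\end{equation}

\emph{Telescoping.} For $j<H'$ let
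\[
\zeta_i=|x_i^{\tau_j}-x_i^{\tau_{j+1}}|/w+A_{j,i}+A_{j+1,i}.
\]
Let $F_j^+$ and $F_j^-$ be the sums $T_{j+1}$ and $T_j$ with their $i$-th terms
multiplied by $\chi(\zeta_i/\delta)$. If $\zeta_i\le2\delta$, the $i$-th terms of
$T_{j+1}$ and $T_j$ agree within $e^{\pm2\delta}$. Otherwise
$\chi(\zeta_i/\delta)=1-\negl$. Therefore
\begin{equation}\label{eq:tele}
T_{j+1}-T_j=F_j^+-F_j^-\pm O(\delta)(T_j+T_{j+1})\pm\negl .
\end{equation}

Within a $j$-block, Lemma \ref{lem:weighted} applies to $F_j^\pm$ with
$\mu=\tO(1)$. For (a), each coefficient is the nondecreasing factor
$\chi(\zeta_i/\delta)$ times a nonincreasing factor in $[0,1]$. So $c_i^*$ is at
most the final value of $\chi(\zeta_i/\delta)$. These values sum to $\tO(N)$, by
\eqref{eq:few} and $\psi_w(x^{\tau_j}-x^{\tau_{j+1}})\le4N$.

For (b), create the sources for both halves of a $(j+1)$-block when that block
begins. Each source keeps CountSketches of $x^t-x^{\tau_j}$ and
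$x^t-x^{\tau_{j+1}}$, restricted to its sample. At each damping it feeds its
estimates of the increments into independent CountSketches for $A_j$ and
$A_{j+1}$. By Fact \ref{fact:cs} and \eqref{eq:few}, it knows each sampled entry
$A$ of these vectors up to $\pm O(\delta^3)(1+A)$. This suffices for (b).

\emph{The estimate.} Sum the estimates of the right side of \eqref{eq:tele}. This
gives $\widetilde T_j=T_j\pm\td(\max_kT_k+\alpha N)$ for all $j$. Let $j$
maximize $\widetilde T_j$. If
$\widetilde T_j>20(|\widetilde T_{H'}|+\alpha N)$, then all the errors are at
most $\widetilde T_j/100$, so \eqref{eq:damp} holds. We then damp $j$ and query
again. Otherwise $\max_kT_k=O(\Phi(x^t)+\alpha N)$, and we output
$\widetilde T_{H'}$.

There are $\poly(n)$ queries. At any time $O(\log^2n)$ instances of Lemma
\ref{lem:weighted} are kept, each with $\tO(L^{3/2})$ bits.
\end{proof}

\section{Symmetric Norms and Frequency Sums}\label{sec:main}

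In this section $G$ and $L$ are as in Theorem \ref{thm:main}. We first show that
the existence of a static algorithm makes the additive error $\td N/L$ harmless.

\begin{lemma}\label{lem:reduce}
There is a list of $\tO(1)$ bumps with the following property. Suppose that for
each bump we are given a number $N$ as in Lemma \ref{lem:scale} and an estimate
$\Phi(x)\pm\td(\Phi(x)+N/L)$. Then we can compute a value in $(1\pm\eps/8)G(x)$.
\end{lemma}

\begin{proof}
We obtain error $O(\eps)$ from a static algorithm of accuracy $\eps/5$, and then
rescale $\eps$. The factors hidden by $\tO$ in this proof do not depend on
$\delta$, so a large $C$ makes $\td$ small enough to absorb them. Write
$k(u)=|\{i:|x_i|\ge u\}|$.

\emph{Soft counts.} Given $0<w\le u$, we show how to compute $\hat k\ge0$ with
\begin{equation}\label{eq:soft}
(1-\td)k(u)-\td\,\psi_w(x)/L\ \le\ \hat k\ \le\ |\{i:|x_i|>u-w\}| .
\end{equation}
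Let $w_0$ be the power of two in $(w/2\Lambda,w/\Lambda]$. Put $w_r=2^rw_0$,
$a_0=u-w/2$ and $a_{r+1}=a_r+\Lambda w_r$. Define
\[
\sigma_r(z)=1/(1+e^{-(z-a_r)/w_r}),\qquad \phi_r=\sigma_r(1-\sigma_{r+1}).
\]
Since $a_r\ge\Lambda w_r/2$, the function $\phi_r$ is a bump of width $w_r$. The
product $\sigma_{r+1}(1-\sigma_r)$ is negligible everywhere, so
$\phi_r=\sigma_r-\sigma_{r+1}\pm\negl$. Hence the first $O(\log n)$ of these
bumps sum to $\sigma_0\pm\negl$ on $[-M,M]$.

Include their mirror images as well. The total of the sums $\Phi(x)$ then lies
between $k(u)$ and $|\{i:|x_i|>u-w\}|$, up to a negligible error. Each bump has
$N=O(\Lambda^2(1+\psi_w(x)))$. Add the estimates, subtract a bound on their
error, and truncate at zero. This gives \eqref{eq:soft}: an additive $\td$ is
absorbed if $k(u)\ge1$, and the lower bound is trivial if $k(u)=0$.

For $w\ge1$ we will also use the inequality
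\begin{equation}\label{eq:dyadic}
\psi_w(x)\le4\sum_{v=1,2,4,\dots;\ v\le w}k(v)\,v^2/w^2 .
\end{equation}

\emph{Symmetric norms.} Use the thresholds $u_j=(1+\eps)^j\le M$, $j\ge0$, with
widths $\eps u_j/2$. Call the results $\hat k_j$. Let $\hat x$ be the vector
whose $i$-th entry is the largest $u_j$ with $\lceil\hat k_j\rceil\ge i$, or zero
if there is none. We output $\|\hat x\|$. By \eqref{eq:soft} and monotonicity,
$\|\hat x\|\le(1+\eps)\|x\|$.

For the lower bound assume $x\ne0$. Let $\one_k$ be a vector with $k$ ones, and
let $\beta$ be $\eps$ divided by the number of thresholds. Call a threshold $u$
\emph{significant} if $u\|\one_{k}\|\ge\beta\|x\|$, where $k=k(u)$.

Fix such a $u$ and let $v\le u$. Then
$v\|\one_{k(v)}\|\le\|x\|\le u\|\one_k\|/\beta$. Consider disjointness with
$q=\lfloor k(v)/k\rfloor$ elements and $t=\lceil4u/(\beta v)\rceil$ players.
Represent each element by a block of $k$ coordinates. Each player adds $1$ to the
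blocks in its set. For disjoint sets the norm is at most
$\|\one_{k(v)}\|\le t\|\one_k\|/4$. Otherwise it is at least $t\|\one_k\|$. The
static algorithm distinguishes the two cases, so $q=O(Lt^2)$ by Fact
\ref{fact:disj}. (If $q\le t^2$ there is nothing to prove.) Thus
$k(v)v^2/u^2=O(Lk/\beta^2)$, and \eqref{eq:dyadic} gives
$\psi_{\eps u/2}(x)=\tO(L)\,k$. Hence $\hat k_j\ge(1-\eps)k(u_j)$ at every
significant threshold.

Round each $|x_i|$ down to a threshold, and delete the entries whose threshold is
not significant. The resulting vector $x'$ has $\|x'\|\ge(1-2\eps)\|x\|$. For
every $u>0$, the number of entries of $\hat x$ that are at least $u$ is at least
$1-\eps$ times the corresponding number for $x'$. So $\hat x$ weakly majorizes
$(1-\eps)x'$, and $\|\hat x\|\ge(1-3\eps)\|x\|$.

\emph{Frequency sums.} Let $g_0$ be the least positive value of $g$. For
$g_j=(1+\eps)^jg_0\le g(M)$ let $u_j$ be the least integer with $g(u_j)\ge g_j$.
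Put $g_{-1}=0$ and $u_{-1}=u_0$. Use threshold $u_j$ with width $u_j-u_{j-1}+1$,
so that $\hat k_j\le k(u_{j-1})$. We output $\sum_j(g_j-g_{j-1})\hat k_j$, which
is at most $(1+\eps)G(x)$. With $k(u_j)$ in place of $\hat k_j$, the sum would be
at least $G(x)/(1+\eps)$. By \eqref{eq:soft}, it remains to show that
$\psi_w(x)=\tO(L)\,G(x)/g_j$ whenever $u=u_j$ has $k(u)\ge1$, where $w$ is its
width.

Note that $g(u-w)\le g_j/(1+\eps)$. Let $k=\lceil10G(x)/(\eps g_j)\rceil$, which
is $O(G(x)/(\eps g_j))$. By \eqref{eq:dyadic} it suffices to prove
$k(v)v^2/w^2=\tO(L)\,k$ for integers $1\le v\le w$. This is clear if $k(v)<k$.
Otherwise $g(v)\le G(x)/k\le g_j/(1+\eps)$.

Consider disjointness with $q=\lfloor k(v)/k\rfloor$ blocks of $k$ coordinates
and $t=\lceil w/v\rceil+1$ players. Each player adds $v$ to its blocks. The last
player then tries each block in turn: on a copy of the memory state, it adds
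$u-w-v$ to that block. For disjoint sets, the entries of the tried block have
magnitude at most $\max\{u-w,v\}$, and the other blocks contribute at most
$k(v)g(v)\le G(x)$. So every trial has value at most
\[
kg_j/(1+\eps)+G(x)\le(1-\eps/2)\,kg_j .
\]
If there is a common block, its trial has value at least $kg_j$. So $O(\log n)$
copies of the static algorithm solve the problem, and $q=O(Lt^2\log n)$ as
required.
\end{proof}

\begin{theorem}[Arbitrary turnstile streams]\label{thm:free}
There is a robust algorithm with $\tO(L^{3/2})$ bits that w.h.p.\ outputs a value
in $(1\pm\eps)G(x)$ at all times.
\end{theorem}

\begin{proof}
Run Lemmas \ref{lem:scale} and \ref{lem:all} for each bump of Lemma
\ref{lem:reduce}. By Lemma \ref{lem:gen} the transcript is good w.h.p.
\end{proof}

\begin{theorem}[Bounded flip number]\label{thm:flip}
On streams of flip number at most $\lambda$, the same guarantee is achieved with
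$\tO(L\lambda^{1/4})$ bits.
\end{theorem}

\begin{proof}
By Theorem \ref{thm:free} we may assume that $\lambda\le L^2$. Put $\alpha=1/L$.
For each bump we run Lemma \ref{lem:scale}. For each possible $N$ we keep the
following structure, and use it only when $N$ is reported.

An implicit vector $A\ge0$, initially zero, records how much each coordinate has
been used. Split $\Phi(x)=F+R$ into a frequently used and a rarely used part:
\[
F=\sum_i\chi(A_i)\phi(x_i),\qquad R=\sum_i(1-\chi(A_i))\phi(x_i).
\]
We estimate $F$ by Lemma \ref{lem:weighted}, with $\mu=O(\alpha\sqrt\lambda)$.

For $R$ we use a pool with budget $J=\tO(\sqrt\lambda)$, floor
$D=\tO(\lambda^{1/4})$, and $B_0D/\alpha$ particles created at the start of the
stream. Here $B_0=\tO(1)$. Each particle has a sample $S$ of rate $1/N$. It adds
up its estimates of the terms $i\in S$ of $R$, divides by $B_0$, and truncates at
$1$. Since $R\le N+\negl$, we can choose $B_0$ so that w.h.p.\ there is no
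truncation. A particle whose charge exceeds $J-1$ reports zero from then on.
Provided that this has negligible probability, a measurement gives
\begin{equation}\label{eq:rare}
\alpha N\,\widetilde Y/D=e^{\pm O(\delta)}(R+\alpha N).
\end{equation}

After each update, make one joint measurement of the pools in use, one for each
bump. Compute $\widehat G$ from the noisy values and the estimates of $F$, using
Lemma \ref{lem:reduce}. If the current output lies in $(1\pm\eps/2)\widehat G$,
announce $\bot$ and keep it. Otherwise publish and reset the output to
$\widehat G$. In each structure in use, also add $\pi\phi(x_i)/\sqrt\lambda$ to
every $A_i$, where $\pi$ is the price of its statistic. As in Lemma
\ref{lem:all}, the particles of the pool and the sources for $F$ keep
CountSketches of $x_S$ and of their estimates of $A_S$.

We check correctness by induction on time. Suppose that all estimates so far were
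accurate. By Fact \ref{fact:flip} there have been at most $\lambda$ publications.
Since $1-\chi\ge1/2$ on $[0,1]$, each of them increased $\sum_i\min\{1,A_i\}$ by
at most $2\pi R/\sqrt\lambda$. By \eqref{eq:rare}, $\pi R=O(\alpha N)$. Therefore
\begin{equation}\label{eq:used}
\sum_i\min\{1,A_i\}=O(\alpha\sqrt\lambda\,N)=O(N).
\end{equation}
This gives condition (a) of Lemma \ref{lem:weighted}. With Fact \ref{fact:cs}, it
also shows that the sampled terms of $F$ and $R$ are computed accurately.

Next consider the charge of a fresh particle. W.h.p., a publication charges it at
most $2\sqrt\lambda\sum_{i\in S}(1-\chi(A_i))\,\Delta A_i+\negl$, where
$\Delta A_i\le1$ is the increment of $A_i$. Since $1-\chi$ is negligible beyond
$3/2$, its total charge is $O(\sqrt\lambda)\sum_{i\in S}\min\{1,A_i\}+\negl$. By
\eqref{eq:used} this is w.h.p.\ $\tO(\sqrt\lambda)$, which is below $J-1$ for a
suitable $J$. So \eqref{eq:rare} holds at the present step too, and $\widehat G$
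is accurate. Fact \ref{fact:flip} shows that the output is correct.

Each pool has $\tO(L\lambda^{1/4})$ particles. Each instance of Lemma
\ref{lem:weighted} uses $\tO(\alpha^{-1}\sqrt{\mu/\alpha})=\tO(L\lambda^{1/4})$
bits.
\end{proof}

\section{An Adversarial Attack Against All Algorithms}\label{sec:attack}

Let $L\ge C$ and $\lambda\ge C\log L$. For small constants $c_1,c_2>0$ put
\[
R=\lfloor c_1\min\{\lambda,L^2\}\rfloor,\quad p=R^{-1/2},\quad
K=\lfloor c_2R^{1/4}\rfloor,\quad N=KL,\quad \rho=\sqrt R/L\le1/2 .
\]
Thus $\rho Np=K$. The constant $C$ is chosen last, so that $K$ is large. The
universe is $[N]\times[N]$. We consider the functions
\[
G_1(x)=\sum_ig(|x_i|),\qquad G_2(x)=\|x\|_1+L\|x\|_{(K)} .
\]
Here $g(0)=0$, $g(1)=1$ and $g(v)=L+2$ for $v\ge2$, and $\|x\|_{(K)}$ is the sum
of the $K$ largest magnitudes.

Both functions have static algorithms with $\tO(L)$ bits. For $G_1$, estimate the
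support size \cite{KNW} and average $g$ over $O(L/\eps^2)$ uniform samples from
the support \cite{JST}. For $G_2$ we use the theorem of \cite{BBCKY} that a
symmetric norm can be approximated with $\tO(\mathrm{mmc}^2)$ bits. Here
$\mathrm{mmc}$ is the largest ratio, over $d\le n$, of the maximum of the norm to
its median on the unit sphere of $\R^d$. With $k=\min\{K,d\}$, the maximum of
$G_2$ is at most $\sqrt d+L\sqrt k$. Since $\|x\|_{(K)}\ge(k/d)\|x\|_1$, the
median is $\Omega(\sqrt d+Lk/\sqrt d)$, which is also $\Omega(\sqrt{Lk})$. So
$\mathrm{mmc}=O(\sqrt L)$.

\begin{theorem}\label{thm:attack}
Suppose that an algorithm maintains a $(1\pm\frac1{100})$-approximation of $G_1$,
or of $G_2$, with probability $2/3$ against every adversary whose stream has flip
number at most $\lambda$. Then it uses
$\Omega(N)=\Omega(L\min\{\lambda^{1/4},\sqrt L\})$ bits. This holds even with a
random oracle, and even if all frequencies lie in $\{0,1,2\}$.
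\end{theorem}

\paragraph{The adversary.}
There are $N$ \emph{slots}. Each is independently \emph{real} with probability
$\rho$, and is a \emph{decoy} otherwise. Each slot has a uniform symbol
$z_i\in[N]$ and a score, initially zero. A slot is \emph{live} if it is real and
has not been accused. In round $0$ the adversary inserts all items $(i,z_i)$.
Round $t=1,\dots,R$ proceeds as follows.
\begin{enumerate}
\item With probability $1/3$ each, let $p_t=p$, let $p_t=p/10$, or draw $p_t$
uniformly from $[p/10,p]$. In the last case the round is a \emph{probe}. Draw
independent bits $b_{i,t}$ of mean $p_t$ for all slots.
\item For each slot $i$, insert $(i,z_i)$ if $i$ is live and $b_{i,t}=1$.
Otherwise insert $(i,X_{i,t})$, where $X_{i,t}$ is a fresh uniform symbol.
\item Set $a_t=1$ if the current estimate is at least $2.35N$ (for $G_2$, at
least $3.35N$), and $a_t=0$ otherwise. Delete the items of Step 2.
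\item In a probe, add $a_t\,p\,(b_{i,t}-p_t)/(p_t(1-p_t))$ to the score of every
unaccused slot $i$. \emph{Accuse} each slot whose score exceeds
$\tau=200R^{1/4}$.
\end{enumerate}

Let $k_t$ be the number of slots in which Step 2 inserts $(i,z_i)$. After that
step, $G_1=2N+Lk_t$ and $G_2=3N+L\min\{k_t,K\}$. So a correct algorithm gives
$a_t=0$ if $k_t\le0.3K$, and $a_t=1$ if $k_t\ge0.4K$.

The bits of a decoy do not affect the stream, so its score is a martingale. Its
increments have variance at most $20p$. By Kolmogorov's inequality, a decoy is
accused with probability at most $20pR/\tau^2=1/2000$. The next lemma shows that
a small algorithm treats most real slots like decoys.

\begin{lemma}\label{lem:needle}
If the algorithm has $s\le c_3N$ bits, for a small constant $c_3$, then the
expected number of accused real slots is at most $\rho N/1000$.
\end{lemma}

\begin{proof}
Let $Q$ consist of all randomness of the algorithm, the choices of the $p_t$, the
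types of the slots, and the symbols $z_i$ and bits of the real slots. For a decoy
put $X_{i,0}=z_i$, and let $X_0$ collect these symbols. For $t\ge1$ let $X_t$
collect the symbols $X_{i,t}$ of all slots, whether used or not. Given $Q$, all
these symbols are independent and uniform. Let $M_t$ be the memory after round
$t$. Given $Q$, the pair $(M_t,a_t)$ is a function of $(M_{t-1},a_{<t},X_t)$,
because the set of live slots is determined by $Q$ and $a_{<t}$.

\emph{One slot.} Fix a value of $Q$ in which slot $i$ is a decoy, and fix the
bits of $i$. Cut the rounds into segments, starting a segment at round $0$ and at
each round with $b_{i,t}=1$. Let $t_j$ be the first round of segment $j$. Its
\emph{message} $\Pi_j$ consists of its answers and the memory at its end. For the
last segment we omit the memory. Put
\[
I_i=\sum_jI(X_{i,t_j};\Pi_j\mid\Pi_{<j}).
\]

Now make slot $i$ real with $z_i=z$, and keep the rest fixed. The only change is
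that $X_{i,t_j}$ is replaced by $z$, unless $i$ has already been accused. Whether
it has been accused is determined by $\Pi_{<j}$. So the likelihood ratio of the
messages is $\prod_jr_j$, where
\[
r_j=\frac{\Pr[\Pi_j\mid\Pi_{<j},\,X_{i,t_j}=z]}{\Pr[\Pi_j\mid\Pi_{<j}]}
\]
before the accusation, and $r_j=1$ after it.

Let $u_j=\sqrt{r_j}-1$ and $A_z=\sum_j\E u_j^2$, with expectations under the
decoy law. Squared Hellinger distance is at most relative entropy, so
$\E_zA_z\le I_i$. Since $\E[r_j\mid\Pi_{<j}]=1$, we have
$\E[u_j\mid\Pi_{<j}]=-\frac12\E[u_j^2\mid\Pi_{<j}]$. Separating the martingale
part gives $\E|\sum_ju_j|\le\sqrt{A_z}+A_z/2$. Moreover,
\[
\Big(1-\prod_jr_j\Big)_+\le2\Big|\sum_ju_j\Big|+4\sum_ju_j^2 .
\]
This is trivial if $\sum_ju_j^2>1/4$, and otherwise it follows from
$\ln(1+u)\ge u-u^2$. So the two laws have total variation distance
$O(\sqrt{A_z})$. By concavity, slot $i$ is accused with probability at most
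\begin{equation}\label{eq:acc}
1/2000+O\big(\sqrt{\E[I_i\mid i\text{ is a decoy}]}\big)
\end{equation}
given that it is real.

\emph{Summing over slots.} Fix $Q$. The terms $j=0$, summed over all decoys, are
at most $\sum_iI(X_{i,0};M_0)\le s$. Now consider a segment $[t,t']$ with
$t\ge1$. Write $a=(a_1,\dots,a_R)$, and treat $M_R$ as empty. The symbols
$X_{\ge t}$ are independent of the past, and the message depends on the past only
through $(M_{t-1},a_{<t})$. So we may condition on $X_{<t}$ in place of the
earlier messages. The term of this segment is then at most
$I(X_{i,t};a,M_{t'}\mid X_{<t})$, which does not depend on the bits of $i$. By
independence, these quantities sum over the decoys to at most
\[
I(X_t;a\mid X_{<t})+I(X_t;M_{t'}\mid a,X_{<t}).
\]

The probability that $[t,t']$ is a segment is the same for all decoys. It is at
most $p^2$ if $t'<R$, and its sum over $t'$ is at most $p$. By the chain rule,
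the first term above sums over $t$ to at most $R$. For each $t'<R$, the second
sums over $t$ to at most $s$. Hence
\[
\E\sum_{i\text{ decoy}}I_i\le s+pR+p^2Rs=2s+\sqrt R .
\]
Since $\rho\le1/2$ and $\sqrt R\le N/K$, the average over $i$ of
$\E[I_i\mid i\text{ is a decoy}]$ is at most $4c_3+2/K$. The lemma follows from
\eqref{eq:acc} and concavity.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:attack}]
Suppose that $s\le c_3N$. By Lemma \ref{lem:needle}, Markov's inequality and a
Chernoff bound, with probability at least $0.98$ the number of live slots stays
in $[\rho N/2,2\rho N]$ throughout. Call a round \emph{regular} if, up to its
start, this number has stayed in range and the algorithm has not erred. Let $T$
be the number of regular rounds among $1,\dots,R$.

Condition on the whole past at the start of a regular round. Let $f(p')$ be the
probability that $a_t=1$ when $p_t=p'$. Differentiating the product measure of
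the bits gives
\[
f'(p')=\E\Big[a_t\sum_{i\text{ live}}\frac{b_{i,t}-p'}{p'(1-p')}\Big].
\]
So the expected increase in the total score of the real slots is
$(f(p)-f(p/10))/2.7$. If $p_t=p$, the mean of $k_t$ is at least $K/2$. If
$p_t=p/10$, it is at most $K/5+1$. As $K$ is large, we have $k_t\ge0.4K$ and
$k_t\le0.3K$ respectively, each with probability at least $0.99$. Thus
$f(p)-f(p/10)\ge0.98-3e_t$, where $e_t$ is the conditional probability of an
error in this round.

At most one regular round contains an error. So the expected total score of the
real slots after round $T$ is at least $(0.98\,\E T-3)/2.7$. On the other hand,
no score ever exceeds $\tau+10$, so this expectation is at most
\[
\rho N(\tau+10)=K\sqrt R\,(\tau+10)=O(c_2R).
\]
For small $c_2$ we get $\E T\le R/10$. Hence $T<R$ with probability at least
$0.9$, and the algorithm errs with probability at least $0.88$.

It remains to bound the flip number. Round $0$ contributes $O(\log N)$. In round
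$t$ the function rises and then falls monotonically, within the range
$[N,(4+k_t/K)N]$. This contributes $O(1+k_t/K)$, and $\E k_t\le K+1$. So the
expected flip number is $O(R+\log N)$, which is at most $\lambda/100$ by the
choice of $c_1$ and $C$. Let the adversary stop just before the flip number would
exceed $\lambda$. It still causes an error with probability at least $0.87$, a
contradiction.
\end{proof}

\end{document}
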